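\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\vr}{\varrho}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sM}{\mathsf{M}}
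\newcommand{\sL}{\mathsf{L}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\yy}{\mathsf{y}}
\newcommand{\LL}{\mathrm{LL}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}

\title[Non-uniqueness with classical velocity]{Non-uniqueness of inhomogeneous incompressible Euler flows with classical velocity and almost Lipschitz density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the density dependent incompressible Euler equations, without external force, on the two- and three-dimensional torus. We construct a continuum of solutions with the same initial data whose velocity is of class $C^{1,\beta}$ and whose density is Lipschitz up to a power of the logarithm. In particular, both are $\alpha$-H\"older continuous for every $\alpha<1$. For such velocities, uniqueness holds when the power of the logarithm is at most two. The proof does not use convex integration. A signal coming from arbitrarily small scales is relayed by infinitely many thin density layers, each of which is Rayleigh--Taylor unstable for a short time and stable afterwards.
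\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the Cauchy problem for the inhomogeneous incompressible Euler equations on $[0,T]\times\T^d$,
\begin{equation}\label{E}
\begin{cases}
\pa_t\vr+\div(\vr u)=0,\\
\pa_t(\vr u)+\div(\vr u\otimes u)+\na p=0,\\
\div u=0,
\end{cases}
\end{equation}
where $\T=\R/2\pi\mathbb Z$ and $d\in\{2,3\}$. The unknowns are the density $\vr>0$, the velocity $u$ and the pressure $p$, all periodic. We ask how much regularity makes a solution unique. Besides H\"older spaces we use the classes $\LL^\kappa$ of functions satisfying
\[
|f(x)-f(x')|\le C|x-x'|\,\log^\kappa\Big(2+\frac1{|x-x'|}\Big).
\]
Each of them is contained in $C^\alpha$ for all $\alpha<1$.

For constant density, convex integration gives non-uniqueness in $C^\alpha$ when $\alpha<1/3$ \cite{DS,Is}. Above this exponent, Vishik \cite{Vi} proved non-uniqueness with an external force. The force was recently removed by Choi \cite{Ch}, Coiculescu \cite{Co}, and Hou, Qin, Song and Zhang \cite{HQSZ1,HQSZ2}. The planar solutions of \cite{Ch,Co} have vorticity in $L^r$ for every finite $r$, and hence velocity in $C^\alpha$ for every $\alpha<1$. In any such example the velocities cannot all be Lipschitz, and in the plane the vorticities cannot all be bounded \cite{Yu}.

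For variable density, local well-posedness is known in spaces that make both $\vr$ and $u$ Lipschitz \cite{Ma,Da,DF}. Conditions for energy conservation are given in \cite{FGGW,CY}. In the presence of gravity, nonlinear Rayleigh--Taylor instability was proved in \cite{HG}, and bounded mixing solutions were constructed in \cite{GKS}. Our starting point is the work of Giri and Koley \cite{GK}. Adapting the scheme of De Lellis and Kwon \cite{DK}, they found infinitely many solutions of \eqref{E} on $\T^3$ with the same data, with non-constant density, and with $\vr,u\in C^\alpha$ for a given $\alpha<1/7$. See also \cite{MQ} for recent progress on compressible flows. In these convex integration results the velocity is again rough.

We show that the density alone can destroy uniqueness, and that it does so already within a logarithmic factor of the Lipschitz class.

\begin{thm}\label{thm}
There is $\kappa<\infty$ with the following property. Let $d\in\{2,3\}$, $T>0$ and $\eta\in(0,1)$. There is a family $(\vr^\vt,u^\vt,p^\vt)$, $\vt\in[0,1]$, of weak solutions of \eqref{E}, all with the same initial density and velocity, such that:
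\begin{enumerate}[(i)]
\item $u^\vt\in C^1([0,T]\times\T^d)\cap L^\infty(0,T;C^{1,\beta}(\T^d))$ for all $\beta<\frac1{100}$, and $\na p^\vt$ is continuous;
\item $|\vr^\vt-1|\le\eta$, and $\vr^\vt\in(\LL^\kappa\cap W^{1,r})([0,T]\times\T^d)$ for all $r<\infty$;
\item if $\vt\ne\vt'$, then $u^\vt$ and $u^{\vt'}$ do not agree on any interval $[0,t]$ with $t>0$.
\end{enumerate}
In particular $\vr^\vt,u^\vt\in C^\alpha([0,T]\times\T^d)$ for every $\alpha<1$.
\end{thm}

These solutions have H\"older continuous vorticity and a unique $C^1$ flow map, which transports the density. The momentum equation holds pointwise, and the local energy equality is satisfied. Hence no energy or renormalization criterion selects one of them. The theorem also shows that Yudovich's uniqueness theorem has no analogue for densities in $C^\alpha$ or $W^{1,r}$, however small the density contrast is. It is optimal up to the value of $\kappa$, by the following elementary fact.

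\begin{thm}\label{thm:uniq}
If the initial density is positive and belongs to $\LL^2(\T^d)$, then for a given initial velocity \eqref{E} has at most one solution $(\vr,u)$ with $\vr$ continuous and $u\in C^1([0,T]\times\T^d)$.
\end{thm}

We have not optimized $\beta$ or $\kappa$, and we do not know whether every $\kappa>2$ is allowed in Theorem~\ref{thm}.

The construction is planar. We start from a smooth homogeneous flow in which the particles on a symmetry axis pass through a minimum of the pressure along that axis. The effective gravity that they feel changes sign there. At distances $\tau_q\to0$ upstream we insert tiny flat layers with density gradient $N_q^2\to\infty$. A short wave on the $q$th layer obeys approximately the Airy equation
\[
\ddot b+N_q^2(t-\tau_q)\,b=0 .
\]
Thus the layer amplifies perturbations until time $\tau_q$ and oscillates afterwards. An amplified wave on layer $q+1$ displaces mass vertically. This produces a weak dipole field, which changes the gravity felt by layer $q$. The amplification outweighs the weakness of this coupling, so a signal can come from $q=\infty$ at time zero.

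The idea of relaying a perturbation through infinitely many unstable stages is not new. Cascades of vortices are used in \cite{Ch,HQSZ1}, which are the closest works in spirit, and weak coupling combined with strong amplification underlies the classical counterexamples to uniqueness in the Cauchy problem \cite{Pl,CJS,Me}. Sequences of density layers were used by C\'ordoba, La\'in-Sanclemente and Mart\'inez-Zoroa \cite{CLM} to obtain blow-up for the forced version of \eqref{E}.

Three points are specific to our problem. First, vorticity is not conserved, so no a priori bound would survive a nonlinear stage of the instability. The reversal of gravity switches each layer off before that stage. Second, a layer is not an equilibrium, and its own errors would be amplified. We prevent this by choosing its initial shape through a two-point boundary value problem in time. That problem is coercive during the unstable phase, as in Brenier's least action principle \cite{Br}. Third, the coupling must not vanish by cancellation. We express it through the balance of impulse and show that its leading term is positive. Throughout, we write the equations in Lagrangian variables, where they lose no derivatives \cite{EM,ZF}.

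Section~\ref{sec:pre} sets up the framework and states two key propositions, from which Theorem~\ref{thm} is deduced in Section~\ref{sec:proof}. A single layer is constructed in Section~\ref{sec:layer}. The signal that it transmits is defined in Section~\ref{sec:signal} and estimated in Section~\ref{sec:est}. The key propositions are proved in Section~\ref{sec:key}. The appendices contain two technical lemmas and the proof of Theorem~\ref{thm:uniq}.

\section{Preliminaries and mathematical framework}\label{sec:pre}

We write $\na^\perp=(-\pa_2,\pa_1)$, $\curl v=\pa_1v_2-\pa_2v_1$ and $\{\phi,\psi\}=\curl(\phi\na\psi)$. Repeated indices $i$ are summed, and $\PP$ is the Leray projector on $\R^2$. A vector field is \emph{symmetric} if its first component is odd and its second component is even in the first variable. We fix a smooth even function $\chi$, nonincreasing on $[0,\infty)$, with $\chi=1$ on $[-1,1]$, $\supp\chi\subset[-2,2]$ and $|\chi'|\le2$. For a $C^1$ function of time with values in a Banach space we set
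\[
|f|_t=\sup_{0\le s\le t}\big(\|f(s)\|+\|\dot f(s)\|\big).
\]
When two objects $f,\tilde f$ are compared, $\delta f=\tilde f-f$.

The background flow is given by the following lemma, proved in Appendix~\ref{app:tech}.

\begin{lem}\label{lem:bg}
There is a smooth symmetric mean-free solution $\bar u$ of the homogeneous Euler equations on $\T^2$ whose initial vorticity $\bar\omega_0$ vanishes near the origin, and for which $\bar g=(\pa_t+\bar u\cdot\na)\bar u_2$ satisfies, at $(t,x)=(0,0)$,
\[
\bar g=0,\qquad|\pa_2\bar g+1|<\tfrac1{20},\qquad|(\pa_t+\bar u\cdot\na)\bar g-1|<\tfrac1{20}.
\]
\end{lem}

\subsection{Parameters}
Given $L\ge100$ and a large $\la_0$, define for $q\ge0$
\[
\la_{q+1}=\la_q^{1+4/L},\qquad\tau_q=\la_q^{-L},\qquad N_q^2=\la_q^6\tau_q^{-3},\qquad\e_q=e^{-\la_q^2},\qquad\ell_q=\e_q^{100}.
\]
Thus $\tau_{q+1}=\la_q^{-4}\tau_q$. We work on $[0,T]$ with $T=2\tau_0$, and rescale time at the end.

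The letters $c,C$ denote positive constants that depend only on $\bar u$ and $\chi$. In particular they do not depend on $q$, $L$ or $\la_0$. For quantities of level $q$ we write
\[
A\lesssim B\ \text{ or }\ A=O_\la(B)\quad\text{if }|A|\le\la_q^CB,\qquad\qquad
A\lessapprox B\ \text{ or }\ A=O_\tau(B)\quad\text{if }|A|\le\tau_q^{-C}B,
\]
and $A\sim B$ if $A\lesssim B\lesssim A$. The meaning is the same for adjacent levels, and $\tau_q\sim\tau_{q+1}$. Only finitely many constants occur. We choose first $L$ and then $\la_0$ so large that, for all of them,
\begin{equation}\label{par}
\la_q^C\tau_q\le\tfrac12\tau_q^{1/2},\qquad\sum_j\tau_j^{-C}\e_j^{1/4}\le1,\qquad e^{-c\la_q^3}\le\e_{q+1}^C .
\end{equation}
We enlarge $\la_0$ without comment when needed, and drop the index $q$ when only one level is involved.

\subsection{The outer flow}
A \emph{signal of level $q$} is a time dependent pair $\mu_q=(\omega_q,\Pi_q)\in H^{-10}(\T^2)\times\R$, where $\omega_q$ is odd in $x_1$ and supported in $\{|x|\le\e_q\}$. It stands for the vorticity and the excess vertical momentum of the $q$th layer. Let $\sS$ be the set of sequences $\mu=(\mu_q)_{q\ge0}$ of signals with
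\[
\|\mu_q\|_{C^{1,1}([0,T];H^{-10}\times\R)}\le\e_q .
\]
We give $\sS$ the product of the topologies of $C^1([0,T];H^{-11}\times\R)$. It is convex, and it is compact by the theorems of Arzel\`a--Ascoli and Tychonoff.

Let $G$ be the Green function of $\Delta$ on $\T^2$. Define the smooth kernel $G_q=G-\frac1{2\pi}\chi(10|x|/\tau_q)\log|x|$ and the operator
\[
\cK_q(\omega,\Pi)=\na^\perp G_q*\omega-(2\pi)^{-2}\,\Pi\,e_2 .
\]
Given $\mu\in\sS$ and $y\in\R$, the \emph{outer flow} $\bV$, the far vorticity $\Omega$ and the centres $\bc_q$ are defined by
\begin{equation}\label{outer}
\begin{gathered}
\bV=\na^\perp G*\Omega+\sum_j(\cK_j\mu_j)(\cdot-\bc_j),\qquad\pa_t\Omega+\bV\cdot\na\Omega=0,\qquad\dot\bc_q=\bV(t,\bc_q),\\
\Omega(0)=\bar\omega_0,\qquad\bc_q(0)=(0,y+\tau_q).
\end{gathered}
\end{equation}

\begin{defn}
Let $\mathbb B_q=\{|x|\le\tau_q/20\}$. An \emph{input of level $q$} is a symmetric, divergence-free and curl-free field $V\in C^{1,1}([0,T];C^{10}(\mathbb B_q))$, of norm at most $C_0$, such that $g(t)=\pa_tV_2(t,0)$ satisfies
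\begin{equation}\label{g}
|g(0)+\tau_q|\le\tau_q/10,\qquad|\dot g-1|\le1/10 .
\end{equation}
Here $C_0$ is a fixed constant depending on $\bar u$. Distances between inputs are measured by $|\cdot|_t$, with values in $C^{10}(\mathbb B_q)$. The unique zero of $g$ is denoted by $t_*$, or $t_*^q$. It lies in $[\frac45\tau_q,\frac54\tau_q]$.
\end{defn}

The next lemma is also proved in Appendix~\ref{app:tech}.

\begin{lem}\label{lem:outer}
For each $\mu\in\sS$ there is a choice of $y$, depending only on $\mu(0)$ and $\dot\mu(0)$, for which the unique solution of \eqref{outer} on $[0,T]$ has the following properties.
\begin{enumerate}[(a)]
\item The fields $\bV$ and $\na^\perp G*\Omega$ are symmetric and bounded by $C$ in $C^{1,1}([0,T];C^{13})$. The centres lie on the axis $x_1=0$, at distance at least $c$ from $\supp\Omega$, and $|\bc_j-\bc_q|=(1+O(t))|\tau_j-\tau_q|$.
\item The field $V^{(q)}[\mu](t,x)=\bV(t,\bc_q(t)+x)$ is an input of level $q$ and depends continuously on $\mu$.
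\item For every $C^1$ signal $\mu'$ of level $j$ we have, on $\mathbb B_q$,
\[
\big|(\cK_j\mu')(\bc_q-\bc_j+\cdot)\big|_t\le\tau_{\min(j,q)}^{-C}|\mu'|_t .
\]
\item Let $\tilde\mu\in\sS$ satisfy $|\delta\mu_j|_0=0$ for all $j$. Put $S(t)=\sum_j|\delta\mu_j|_t$ and $V^\sharp=\sum_j(\cK_j\delta\mu_j)(\bc_q-\bc_j+\cdot)$. Then
\[
|\delta V^{(q)}-V^\sharp|_t\le C\Big(S(t)+\sup_{s\le t}|V^\sharp(s,0)|\Big),\qquad|\delta V^{(q)}|_t\le\tau_q^{-C}S(t).
\]
\end{enumerate}
\end{lem}

\subsection{Layers}
Fix a level. The particles of a layer are labelled by $a\in\R^2$ and have density $1+\ell\theta(a)$, where
\[
\theta(a)=\e^{-1}\chi(\e^9a_1)F(\e a_2),\qquad F(r)=-\chi(r/4)\int_0^{N^2r}\chi .
\]
The function $F$ is odd, and $\theta$ is supported in the rectangle $\Sigma=\{|a_1|\le2\e^{-9},\ |a_2|\le8\e^{-1}\}$. The stratification $n=-\pa_2\theta$ satisfies
\begin{equation}\label{n}
-1\le n\le N^2,\qquad n=N^2\ \text{ for }|a|\le(N^2\e)^{-1},\qquad\|\na n\|_{C^4}+\|\pa_1\theta\|_{C^4}\lessapprox\e .
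\end{equation}
The one-sided bound $n\ge-1$ is essential. We also put $\zeta(a)=\chi(\e^9|a|/3)$, which equals $1$ near $\Sigma$.

For an input $V$ let
\[
\nu=\pa_2V_2(t,0),\qquad\sigma=\exp\int_0^t\nu,\qquad\Lambda=\operatorname{diag}(\sigma^{-1},\sigma),\qquad V^{\rm rem}=V-V(t,0)-\na V(t,0)x .
\]
By symmetry, $\na V(t,0)=\operatorname{diag}(-\nu,\nu)=\dot\Lambda\Lambda^{-1}$. Let $H$ be the space of symmetric vector fields in $H^4(\R^2)$, and let $\cX=H\times\PP H$. The unknowns are $z=(\xi,m)\in\cX$ and $W\in H$. With
\[
Z=\Lambda(a+\xi),\qquad U=W+\na V(t,0)Z+\zeta\,\ell^{-1}V^{\rm rem}(\ell Z),\qquad J=\{Z_1,Z_2\},\qquad\varpi=\{W_i,Z_i\},
\]
the equations are
\begin{gather}
\{W_1,Z_2\}+\{Z_1,W_2\}=0,\qquad\varpi+\ell\{\theta U_i,Z_i\}=\curl m,\label{ell}\\
\dot Z=U,\qquad\dot m=\PP\Big(\theta\na\big(\tfrac\ell2|U|^2-gZ_2\big)\Big).\label{evo}
\end{gather}

\begin{defn}A \emph{layer driven by $V$} is a solution of \eqref{ell}--\eqref{evo} on $[0,T]$ such that $\curl m(0)$ is supported in $\Sigma$ and $|z|_T+|W|_T\lessapprox\e$. Its \emph{output} is the signal $(\omega,\Pi)$ given by
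\begin{equation}\label{out}
\langle\omega,\varphi\rangle=\ell^2\int_\Sigma\varphi(\ell Z)\,\varpi\,da,\qquad\Pi=\ell^3\int\theta\,\big(V_2(t,0)+\ell U_2\big)J\,da .
\end{equation}
\end{defn}

Let us explain these equations. The map $Z(t,\cdot)$ is a $C^2$ diffeomorphism of $\R^2$, and $\ell Z$ is the position of a particle relative to the centre. By \eqref{evo} and \eqref{ell}, $\curl m$ and $\varpi$ remain supported in $\Sigma$. The field $w\in L^2(\R^2)$ defined by $w(\ell Z)=\ell W$ is divergence-free by \eqref{ell}, and its curl is $\omega$. So $w$ is the Biot--Savart field of $\omega$ in the plane. Near $\Sigma$ we have
\begin{equation}\label{flow}
\ell\dot Z=(w+V)(t,\ell Z)-V(t,0).
\end{equation}
Hence, near $\Sigma$, $J$ does not depend on time and $\varpi=\{U_i,Z_i\}$. Differentiating the second equation in \eqref{ell} and using \eqref{evo}, we obtain there
\begin{equation}\label{vort}
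\dot\varpi=\{\dot U_i,Z_i\}=-\big\{\theta\,(ge_2+\ell\dot U)_i,Z_i\big\},
\end{equation}
which is the vorticity equation in Lagrangian variables.

\subsection{The key propositions}
A \emph{configuration} is a pair $(\mu,z)$, with $\mu\in\sS$ and $z=(z_q)_{q\ge0}$, such that each $z_q$ is a layer driven by $V^{(q)}[\mu]$ with output $\mu_q$.

\begin{prop}[Reference configuration]\label{prop:ref}
There exists a configuration $(\mu,z)$.
\end{prop}

\begin{prop}[Bifurcation]\label{prop:bif}
The configuration in Proposition~\ref{prop:ref} can be chosen so that there are configurations $(\mu^\vt,z^\vt)$, $\vt\in[0,1]$, with
\[
z_q^\vt(0)=z_q(0),\qquad|\mu_q^\vt-\mu_q|_0=0\qquad\text{for all }q .
\]
Moreover, if $\vt\neq\vt'$, then $|\mu^\vt_q-\mu_q^{\vt'}|_{2\tau_q}>0$ for all large $q$.
\end{prop}

\section{Proof of Theorem \ref{thm}}\label{sec:proof}

We assume the two propositions. It suffices to treat $d=2$, since a planar solution extends to $\T^3$ independently of $x_3$, with $u_3=0$. It also suffices to treat $T=2\tau_0$, because \eqref{E} is invariant under $(\vr,u,p)(t)\mapsto(\vr,ku,k^2p)(kt)$.

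Given a configuration, let $X^{(q)}=\bc_q+\ell_qZ$, and define $\vr_q$ by $\vr_q(t,X^{(q)}(t,a))=\ell_q\theta(a)$ for $a\in\Sigma$ and $\vr_q=0$ elsewhere. By Lemma~\ref{lem:outer}(a), the sets $X^{(q)}(t,\Sigma)$ are pairwise disjoint, avoid $\supp\Omega$, and accumulate at a single point. Put
\[
\vr=1+\sum_q\vr_q,\qquad u=\na^\perp G*\Big(\Omega+\sum_q\omega_q(\cdot-\bc_q)\Big)-(2\pi)^{-2}\sum_q\Pi_q\,e_2 .
\]

\smallskip\noindent\emph{Regularity.}
The planar Biot--Savart field $w^{(q)}$ of $\omega_q(\cdot-\bc_q)$ satisfies $w^{(q)}(t,X^{(q)})=\ell_qW$. Since $H^4\subset C^2$, it is $C^1$ in $(t,x)$, and for $|x-\bc_q|\le1$
\[
|w^{(q)}|+|\na_{t,x}w^{(q)}|\lessapprox\e_q,\qquad|\na^2w^{(q)}|\lessapprox\e_q\ell_q^{-1}.
\]
On that disc, the periodic field $\na^\perp G*\omega_q(\cdot-\bc_q)$ differs from $w^{(q)}$ by a convolution with a smooth kernel. For $|x-\bc_q|\ge\frac12$ it is itself such a convolution. These convolutions are $O(\e_q)$ in $C^1_tC^2_x$. As $\sum_q\tau_q^{-C}\e_q^{1-100\beta}<\infty$ for $\beta<\frac1{100}$, the velocity has the regularity stated in (i).

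Next, $|\vr_q|\le\e_q$ and $|\na_{t,x}\vr_q|\le CN_q^2$, and $\supp\vr_q$ has measure at most $\e_q$. So $|\vr-1|\le\e_0\le\eta$, and $\vr\in W^{1,r}$ for all $r<\infty$. With $\kappa=3+3L/2$ we have $N_q^2=\log^\kappa(1/\e_q)$, and therefore
\[
\min(N_q^2r,\e_q)\le Cr\log^\kappa(2+1/r)\qquad(r>0).
\]
Since the $\vr_q$ have disjoint supports, $\vr\in\LL^\kappa$.

\smallskip\noindent\emph{The equations.}
Clearly $\div u=0$. By the definition of $G_j$ and the separation of the centres, $u=\bV+w^{(q)}$ on $\bc_q+\mathbb B_q$, and $u=\bV$ near $\supp\Omega$. By \eqref{flow}, $X^{(q)}(\cdot,a)$ is a trajectory of $u$ for $a$ near $\Sigma$. Thus $\vr$ is transported by $u$.

Consider the continuous field $\mathcal F=\vr(\pa_tu+u\cdot\na u)$. Near $\Sigma$ we have $\mathcal F\circ X^{(q)}=(1+\ell\theta)(ge_2+\ell\dot U)$, and so, by \eqref{vort},
\[
\ell J\,(\curl\mathcal F)\circ X^{(q)}=\big\{(1+\ell\theta)(ge_2+\ell\dot U)_i,Z_i\big\}=0 .
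\]
Away from the layers and their accumulation point, $\vr=1$ and $\curl\mathcal F=\pa_t\Omega+u\cdot\na\Omega=0$. A bounded field that is curl-free off one point is curl-free, so $\curl\mathcal F=0$ on $\T^2$. By \eqref{out} and symmetry, $\int\vr_qu=\Pi_qe_2$. Hence $\int\vr u=0$ and $\int\mathcal F=\frac d{dt}\int\vr u=0$. It follows that $\mathcal F=-\na p$ for a periodic $p$. This proves \eqref{E}, (i) and (ii).

\smallskip\noindent\emph{Non-uniqueness.}
The configurations of Proposition~\ref{prop:bif} have the same $z_q(0)$, $\mu_q(0)$ and $\bc_q(0)$. So the corresponding solutions have the same initial data. Suppose that two of them have the same velocity on $[0,t]$. On this interval they then have the same flow, hence the same $\vr_q$, $\Pi_q$ and $X^{(q)}(\cdot,\Sigma)$. Restricting the vorticity to the latter sets, we see that they have the same $\omega_q(\cdot-\bc_q)$ and $\Omega$. Therefore $\bV$, $\bc_q$ and $\mu_q$ also coincide on $[0,t]$, and Proposition~\ref{prop:bif} gives $\vt=\vt'$. \qed

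\section{Construction of density and velocity perturbations}\label{sec:layer}

In this section and the next we fix a level and an input $V$.

\subsection{Reduction to an ordinary differential equation}
Regard $z\in\cX$, $\sigma$, and a symmetric divergence-free $V\in C^{10}(\mathbb B)$ as independent variables, with $\|z\|+|\sigma-1|\le c$ and $\|V\|\le2C_0$. We call a function of these variables \emph{negligible} if its $C^2$ norm is at most $\e^{60}$. Define
\[
\sM=\PP\Lambda^2\ \text{ on }\PP H,\qquad\cN\xi=\PP(1-\Delta)^{-2}\big(n\,e_2\,(1-\Delta)^2\xi_2\big),\qquad\cL(\xi,m)=(\sM^{-1}m,\,-g\sigma\cN\xi).
\]
By \eqref{n}, the operator $\cN$ differs from $\xi\mapsto\PP(n\xi_2e_2)$ by $O_\tau(\e)$ in the operator norm of $H$.

\begin{lem}\label{lem:ode}
Equations \eqref{ell} determine $W=\Lambda v$ uniquely, and
\begin{equation}\label{v}
v=\mathsf V(\xi,\sigma)m+\text{negligible},\qquad\mathsf V(0,\sigma)=\sM^{-1},
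\end{equation}
where the smooth operator-valued map $\mathsf V$ does not depend on $q$. The system \eqref{evo} takes the form
\begin{equation}\label{ODE}
\dot z=\cL z+\cR(z,\sigma,g,V),
\end{equation}
where $\cR$ is $C^2$ and
\[
\|\cR\|+\|\pa_{(\sigma,g,V)}\cR\|\lessapprox\e^2+\|z\|^2,\qquad\|\pa_z\cR\|\lessapprox\e+\|z\| .
\]
The output \eqref{out} is a function of $(z,\sigma,V)$ with $C^2$ norm at most $\ell$.
\end{lem}

\begin{proof}
The bilinear map $(\phi,\psi)\mapsto\na\Delta^{-1}\{\phi,\psi\}$ is bounded from $H^4\times H^4$ to $H^4$. Indeed, the $L^2$ bound follows from $\{\phi,\psi\}=\curl(\phi\na\psi)$, and the gradient is bounded because $H^3$ is an algebra. In terms of $v$, equations \eqref{ell} read
\begin{gather*}
\div v+\{v_1,\xi_2\}+\{\xi_1,v_2\}=0,\\
\curl(\Lambda^2v+\ell\theta\Lambda U)+\{(\Lambda^2v+\ell\theta\Lambda U)_i,\xi_i\}=\curl m .
\end{gather*}
On $\supp\zeta$ we have $|a|\le6\e^{-9}$ and $|\theta|\le2\e^{-1}$, and $V^{\rm rem}$ vanishes to second order at $0$. Hence, for bounded $v$, the expressions
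\[
\zeta\ell^{-1}V^{\rm rem}(\ell Z),\qquad\ell\theta U,\qquad\ell|U|^2\na\theta
\]
are $O_\tau(\ell\e^{-27})$ in $H^4$, together with two derivatives in $(v,\xi,\sigma,V)$. Apply $\na\Delta^{-1}$ to the first equation and $\na^\perp\Delta^{-1}$ to the second, and add. We obtain an affine equation for $v$ whose linear part is close to the identity. A Neumann series gives \eqref{v}.

Since $\PP(\theta\na\phi)=-\PP(\phi\na\theta)$, the system \eqref{evo} becomes
\[
\dot\xi=v+\text{negligible},\qquad\dot m=g\sigma\,\PP(\xi_2\na\theta-\theta e_2)+\text{negligible}.
\]
As $F$ is odd, $\theta=\pa_2\Theta$ with $\Theta$ supported in $\Sigma$. Therefore
\begin{equation}\label{hydro}
\|\PP(\theta e_2)\|_{H^4}\le\|\pa_1\Theta\|_{H^4}\lessapprox\e^7|\Sigma|^{1/2}\lessapprox\e^2 .
\end{equation}
Together with \eqref{n}, this proves \eqref{ODE}. The last assertion follows from $|\Sigma|\le C\e^{-10}$ and $H^{10}\subset C^8$.
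\end{proof}

Since $g$ is Lipschitz, every layer satisfies $\|z\|_{C^{1,1}}\lessapprox1$. Thus the outputs of layers satisfy
\begin{equation}\label{outest}
\|\mu\|_{C^{1,1}}\lessapprox\ell,\qquad|\delta\mu|_t\lessapprox\ell\,\big(|\delta z|_t+|\delta V|_t\big).
\end{equation}

\subsection{Building blocks}
Our building block is the wave packet
\[
f=c_f\na^\perp\big(\chi(2N^2\e|a|)\sin a_1\big)\in\PP H,
\]
with $c_f>0$ chosen so that $\|f\|_{L^2}=1$. It is supported where $n=N^2$, and $\|f\|_{H^4}\le C$, $\|f_1\|_{H^4}\lessapprox\e$. Consequently $\sM f=\sigma^2f+O_\tau(\e)$ and $\cN f=N^2f+O_\tau(\e)$. For $\yy\in\R^2$ we regard $\yy f$ as an element of $\cX$. Then
\begin{equation}\label{quasi}
\|\cL(\yy f)-(\sL\yy)f\|\lessapprox\e|\yy|,\qquad\sL=\begin{pmatrix}0&\sigma^{-2}\\-N^2g\sigma&0\end{pmatrix},
\end{equation}
and the same bound holds for the derivatives in $(g,\sigma)$. The system $\dot\bb=\sL\bb$ says that $\bb=(b,\sigma^2\dot b)$ and
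\begin{equation}\label{airy}
\tfrac d{dt}(\sigma^2\dot b)+N^2g\sigma b=0 .
\end{equation}
Let $b^\pm$ solve \eqref{airy} with
\[
\dot b^+(0)=b^+(0),\quad b^+(t_*)=1;\qquad b^-(0)=1,\quad b^-(t_*)=0 .
\]
From now on
\[
b=b^++b^-,\qquad\mathfrak w=\det(\bb^-,\bb^+),\qquad E(t)=b^+(\min(t,t_*)),\qquad\gamma^2=N^2|g|/\sigma .
\]
The Wronskian $\mathfrak w$ is constant. By \eqref{g}, we have $\gamma\le C\la^3/\tau$ on $[0,t_*]$ and $\gamma\ge c\la^3/\tau$ on $[0,t_*/2]$.

\begin{lem}\label{lem:airy}
The functions $b^\pm$ are well defined, and the following holds.
\begin{enumerate}[(a)]
\item $E$ is positive and nondecreasing, $E(0)\le e^{-c\la^3}$, $E(4\tau_{q+1})\le2E(0)$, and $\mathfrak w\sim E(0)/\tau$.
\item On $[0,t_*]$ we have $0\le b^\pm\le1$ and $|\dot b^\pm|\le C\la^3/\tau$, and both components of $\bb^+$ are at least $E/2$.
\item On $[0,T]$ we have $|\bb^+|\lessapprox E$ and $|\bb^-|\lessapprox E(0)/E$.
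\item If $q\ge1$, then $|b^+|+\tau|\dot b^+|+\tau^2|\ddot b^+|\lesssim1$ on $[0,2\tau_{q-1}]$.
\end{enumerate}
\end{lem}

\begin{proof}
On $[0,t_*]$ the quotient $\rho=\sigma^2\dot b^+/b^+$ solves $\dot\rho=\sigma^2\gamma^2-\sigma^{-2}\rho^2$ with $\rho(0)=1$. By comparison, $\frac12\le\rho\le C\la^3/\tau$ on $[0,t_*]$, and $\rho\ge c\la^3/\tau$ on $[t_*/4,t_*/2]$. Since $\tau_{q+1}=\la^{-4}\tau$, this gives the claims on $E$, and those on $b^+$ in $[0,t_*]$. On the same interval,
\[
b^-(t)=\mathfrak w\,b^+(t)\int_t^{t_*}(\sigma b^+)^{-2},\qquad\sigma^2\dot b^-=\rho\,b^--\mathfrak w/b^+ .
\]
At $t=0$ the integral lies between $c\tau\la^{-3}E(0)^{-2}$ and $C\tau E(0)^{-2}$. Hence $c\le\mathfrak w\tau/E(0)\le C\la^3$, and (c) holds on $[0,t_*]$. The function $\sigma^2\dot b^-$ is nondecreasing, negative at $t_*$, and at least $-\mathfrak w/E(0)$ at $0$. This completes (a) and (b).

On $[t_*,t_*+\tau\la^{-3}]$, the quantity $|b|+\tau|\dot b|$ grows by at most a factor $O_\la(1)$, for any solution $b$ of \eqref{airy}. Afterwards, the energy $e=\sigma^2\dot b^2+N^2g\sigma b^2$ satisfies $\dot e\le Ce/(t-t_*)$ by \eqref{g}. So it grows at most like a fixed power of $\la^3(t-t_*)/\tau$. This gives (d) and the rest of (c).
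\end{proof}

\subsection{Linear estimates}
\begin{lem}\label{lem:lin}
\begin{enumerate}[(a)]
\item Solutions of $\dot z=\cL z$ satisfy $\|z(t)\|\lessapprox\frac{E(t)}{E(s)}\|z(s)\|$ for $0\le s\le t\le T$.
\item There is a linear operator $\mathcal G$ on $C([0,T];\cX)$, with $\|\mathcal G\|\lessapprox1$ and depending continuously on $V$, such that $z=\mathcal GR$ solves $\dot z=\cL z+R$ with $m(0)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
After conjugation with $(1-\Delta)^2$ we may work in $L^2$, with $\cN\xi=\PP(n\xi_2e_2)$.

(a) Let $v=\sM^{-1}m$, $e'=\|\Lambda\xi\|$ and $e''=\|\Lambda v\|$. Then $\dot\xi=v$ and
\begin{equation}\label{kin}
\tfrac12\tfrac d{dt}\|\Lambda v\|^2=-g\sigma\int n\,\xi_2v_2+O(\|v\|^2).
\end{equation}
On $[0,t_*]$, the bound $|n|\le N^2$ gives $\dot e'\le e''+Ce'$ and $\dot e''\le\gamma^2e'+Ce''$. For large $C'$, the pair $e^{C't}(\sigma b^+,\sigma\dot b^+)$ is a supersolution of this cooperative system. By Lemma~\ref{lem:airy}(b),(c), the claim follows for $t\le t_*$.

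On $[t_*,T]$ we have $g\ge0$. Since $n+1\ge0$, we may use the energy
\[
e=\|\Lambda v\|^2+g\sigma\int(n+1)\xi_2^2+\|\xi\|^2 .
\]
By \eqref{kin},
\[
\dot e\le Ce+C\int(n+1)\xi_2^2\le C\Big(1+\frac1{g+N^{-2}}\Big)e .
\]
As $\dot g\ge9/10$, the energy grows by at most a factor $N^C$.

(b) Write $R=(R^\xi,R^m)$, and impose the boundary conditions
\[
m(0)=0,\qquad(1-\PP)\xi(0)=0,\qquad\PP\xi(t_*)=0 .
\]
Set $r(t)=\int_0^tR^\xi-\PP\int_0^{t_*}R^\xi$ and $\xi=r+\xi'$. The problem is to find a divergence-free $\xi'$ with
\[
\tfrac d{dt}(\sM\dot\xi')+g\sigma\cN\xi'=R^m-g\sigma\cN r,\qquad\dot\xi'(0)=0,\qquad\xi'(t_*)=0 .
\]
The associated quadratic form is $\int_0^{t_*}\big(\|\Lambda\dot\xi'\|^2+|g|\sigma\int n(\xi_2')^2\big)dt$. It is at least $\frac12\int_0^{t_*}\|\dot\xi'\|^2$, because $n\ge-1$ and $t_*$ is small. The Lax--Milgram theorem gives a unique solution, with $\|z\|\lessapprox\sup\|R\|$ on $[0,t_*]$. Part (a) extends the solution and the bound to $[0,T]$.

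Unique solvability also shows that, for $\dot z=\cL z$ with $m(0)=0$, the map $\xi(0)\mapsto\xi(t_*)$ is an isomorphism of $\PP H$. By Duhamel's formula, $\mathcal G$ can be expressed through its inverse, the propagator of $\cL$, and $t_*$. All three depend continuously on $V$.
\end{proof}

\subsection{The tuned layer}
\begin{lem}\label{lem:tuned}
For each input $V$ there is a layer $z$ driven by $V$, depending continuously on $V$ in the norm $|\cdot|_T$, such that
\begin{equation}\label{tuned}
|z-\e\,\bb f|_T\lessapprox\e^2 .
\end{equation}
\end{lem}

\begin{proof}
Write $z=\e\bb f+z'$, and solve
\[
z'=\mathcal G\Big(\e\big(\cL(\bb f)-(\sL\bb)f\big)+\cR(\e\bb f+z',\sigma,g,V)\Big).
\]
By \eqref{quasi} and Lemmas~\ref{lem:ode}--\ref{lem:lin}, on the ball of radius $\e^{3/2}$ in $C([0,T];\cX)$ the right side has size $O_\tau(\e^2)$ and Lipschitz constant $O_\tau(\e)$. So there is a unique fixed point in this ball, and it is continuous in $V$. The equation controls $\dot z'$, and \eqref{v} controls $W$. Finally, $m(0)$ is a multiple of $f$, and is therefore supported in $\Sigma$.
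\end{proof}

We call $z$ the \emph{tuned layer}. Its decaying part $b^-$ will receive the incoming signal, and its growing part $b^+$ will transmit the amplified one.

\section{Definition of the transmitted signals}\label{sec:signal}

The bound \eqref{outest} is far from sharp. To find the leading part of the output of a layer, we introduce the moments
\[
I=\ell^{-1}\int Z_1\varpi,\qquad Q=\int Z_1Z_2\,\varpi,\qquad Y=\int\theta Z_2J,\qquad M=\int\theta J .
\]
The mass $M$ is constant in time, and $I$, $Q$, $Y$, $\dot Y$ and $\ell^{-1}M$ are all bounded by $\ell^{-2}$. We write $[I,Q]$ for the distribution $\varphi\mapsto I\pa_1\varphi(0)+Q\pa_1\pa_2\varphi(0)$. Let $\hat v=\operatorname{adj}(\mathrm{Id}+\na\xi)\,v$, where $\operatorname{adj}$ is the adjugate matrix.

\begin{lem}\label{lem:mom}
There are negligible functions $r_0,\dots,r_4$ such that every layer satisfies
\begin{align*}
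\omega&=\ell^4\big([I,Q]+r_0\big),\qquad\Pi=\ell^4\dot Y+\ell^3M\,V_2(t,0),\\
\dot Y&=\nu Y+\Phi+r_1,\qquad\Phi:=\sigma\int\hat v\cdot\big(\PP(\theta e_2)-\xi_2\na\theta\big),\\
\dot Q&=gY+\Psi+r_2+\dot r_3,\qquad\Psi:=\int(W_1^2-W_2^2)J,\\
\dot I&=-\nu I+\pa_1\pa_2V_1(t,0)\,Q+\ddot Y+\ell^{-1}gM+r_4 .
\end{align*}
\end{lem}

\begin{proof}
Since $\varpi$ is odd in $a_1$, we may assume that the test function in \eqref{out} is odd in $x_1$. Then
\[
\varphi=\pa_1\varphi(0)x_1+\pa_1\pa_2\varphi(0)x_1x_2+O(|x|^3).
\]
The remainder contributes $O_\tau(\ell^5\e^{-27}|\Sigma|^{1/2})=O_\tau(\ell^4\e^{68})$, and so do its derivatives in $(z,\sigma,V)$. This gives the formula for $\omega$. The formula for $\Pi$ is immediate.

The field $\hat v=J(\na Z)^{-1}W$ is the Piola transform of a divergence-free field, so $\div\hat v=0$. Moreover $JW_2=\sigma(\hat v_2+\hat v\cdot\na\xi_2)$. Hence $\int\theta W_2J=\Phi$, which gives the equation for $Y$.

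By \eqref{vort}, for smooth $\varphi$,
\[
\frac d{dt}\int\varphi(Z)\varpi=\int U\cdot\na\varphi(Z)\,\varpi+\int\theta\,(ge_2+\ell\dot U)\cdot\na^\perp\varphi(Z)\,J .
\]
We take $\varphi=x_1x_2$ and $\varphi=x_1$. Since $\div(w\omega)=\curl\div(w\otimes w)$ and $w=O(|x|^{-2})$ at infinity, the contribution of $W$ to the first integral is $-\int W\otimes W:\na\na^\perp\varphi\,J$. This equals $\Psi$ and $0$, respectively. The contribution of $\na V(t,0)Z$ is $0$ and $-\nu\ell I$, respectively.

For $\varphi=x_1$, the second integral equals $gM+\ell\ddot Y$. We expand the odd function $V_1^{\rm rem}$ as above and obtain the equation for $I$. For $\varphi=x_1x_2$, the contribution of $V^{\rm rem}$ is negligible, and the second integral equals
\[
gY+\frac d{dt}\,\ell\!\int\theta\,(U_2Z_2-U_1Z_1)J-\ell\!\int\theta\,(U_2^2-U_1^2)J .
\]
The last two integrals, with their factor $\ell$, are $O_\tau(\ell\e^{-29})$ in $C^2$ and hence negligible.
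\end{proof}

We now define the profile of the transmitted signal. Put $h=(b^+)^2$ and $Y^\circ=\sigma N^2h$. Let $Q^\circ$ and $I^\circ$ vanish at $t=0$ and solve
\[
\dot Q^\circ=gY^\circ-2\sigma^2(\dot b^+)^2,\qquad\dot I^\circ=-\nu I^\circ+\pa_1\pa_2V_1(t,0)\,Q^\circ+\ddot Y^\circ .
\]
Set
\[
\mu^\circ=\ell^4\e^2\big([I^\circ,Q^\circ],\ \dot Y^\circ\big).
\]
By Lemma~\ref{lem:airy}(c),
\begin{equation}\label{circ1}
|\mu^\circ|_t\lessapprox\ell^4\e^2E(t),\qquad\|\mu^\circ\|_{C^{1,1}}\lessapprox\ell^4\e^2 .
\end{equation}
If $q\ge1$, then Lemma~\ref{lem:airy}(d) and $\tau^{-2}\le\tau N^2$ give, on $[0,2\tau_{q-1}]$,
\begin{equation}\label{circ2}
|Q^\circ|+|\dot Q^\circ|\lesssim\tau N^2,\qquad|I^\circ|+|\dot Y^\circ|+|\dot I^\circ-N^2\ddot h|\lesssim\frac{N^2}\tau,\qquad|\ddot Y^\circ|+N^2|\ddot h|\lesssim\frac{N^2}{\tau^2}.
\end{equation}
Since $Y^\circ(0)$ and $\dot Y^\circ(0)$ are $O_\tau(E(0))$, while $Y^\circ(t_*)\ge N^2/2$, we have $\sup_{[0,t_*]}|\ddot Y^\circ|\ge cN^2\tau^{-2}$. Hence
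\begin{equation}\label{circ3}
|\mu^\circ|_{2\tau_q}\sim|\mu^\circ|_{2\tau_{q-1}}\sim\ell^4\e^2N^2\tau^{-2}\qquad(q\ge1).
\end{equation}
Finally, for a second input $\tilde V$ we define the \emph{amplitude}
\begin{equation}\label{amp}
\cA[\tilde V]=\frac1{\mathfrak w}\int_0^{t_*}\det(\bb^-,\delta\sL\,\bb)\,dt=-\frac1{\mathfrak w}\int_0^{t_*}\Big(N^2\delta(g\sigma)\,b\,b^-+\sigma^4\delta(\sigma^{-2})\,\dot b\,\dot b^-\Big)dt .
\end{equation}
Here $b^\pm$, $\mathfrak w$ and $t_*$ belong to $V$.

\section{Estimates of the transmitted signals}\label{sec:est}

\subsection{Response of one layer}
We now change the input of a tuned layer while keeping its initial state.

\begin{prop}\label{prop:resp}
Let $V,\tilde V$ be inputs, let $z$ be the tuned layer of $V$, and put $\iota(t)=|\delta V|_t$. Suppose that $\iota(0)=0$ and that, for some $\bar A\le\e$,
\begin{equation}\label{hyp}
\iota(t)\le\bar A\,\big(E(0)+\e E(t)\big)\qquad\text{for }t\le2\tau .
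\end{equation}
Then the solution $\tilde z$ of \eqref{ODE} with input $\tilde V$ and $\tilde z(0)=z(0)$ exists on $[0,T]$ and is a layer. For all $t\le T$, the difference of the outputs satisfies
\begin{align}
|\delta\mu|_t&\lessapprox\ell\,\Xi(t),\qquad\Xi(t):=E(t)\sup_{s\le t}\frac{\iota(s)}{E(s)},\label{crude}\\
\big|\delta\mu-\cA[\tilde V]\mu^\circ\big|_t&\lessapprox\ell^4\e^3\bar A+\ell\,\iota(t).\label{sharp}
\end{align}
\end{prop}

No smallness of $\iota$ is assumed after time $2\tau$.

\begin{proof}
We have $\iota\le\Xi$. By \eqref{hyp}, $\Xi\le2\bar AE$ on $[0,2\tau]$. Since $E=1$ afterwards,
\begin{equation}\label{Xi}
\Xi(t)\le2\bar A+\iota(t)\qquad\text{for }t\le T .
\end{equation}

\smallskip\noindent\emph{Step 1: existence.}
As long as $\|\tilde z\|\lessapprox\e$, Lemma~\ref{lem:ode} gives
\begin{equation}\label{diff}
\delta\dot z=\cL\,\delta z+(\delta\cL)\tilde z+O_\tau\big(\e\|\delta z\|+\e^2\iota\big),\qquad\|\delta\cL\|\lessapprox\iota .
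\end{equation}
We apply Duhamel's formula and Lemma~\ref{lem:lin}(a), divide by $E$, and absorb the term $\e\|\delta z\|$. This yields
\begin{equation}\label{dz}
|\delta z|_t\lessapprox\e\,\Xi(t).
\end{equation}
On $[0,2\tau]$ the right side is at most $2\e^2$, so a continuity argument shows that $\tilde z$ exists there. The zero of $\tilde g$ is less than $2\tau$. By Lemma~\ref{lem:lin}(a) for $\tilde V$, the propagator of $\tilde\cL$ is therefore $O_\tau(1)$ on $[2\tau,T]$. Since $\|\cR\|\lessapprox\e^2+\|\tilde z\|^2$, a second continuity argument extends $\tilde z$ to $[0,T]$ with $\|\tilde z\|\lessapprox\e$. Thus $\tilde z$ is a layer, \eqref{dz} holds on $[0,T]$, and \eqref{crude} follows from \eqref{outest}.

\smallskip\noindent\emph{Step 2: the amplified wave.}
Write $\cA=\cA[\tilde V]$. We claim that $|\cA|\lessapprox\bar A$ and
\begin{equation}\label{wave}
|\delta z-\e\cA\,\bb^+f|_t\lessapprox\e^2\bar A+\e\,\iota(t)\qquad\text{for }t\le T .
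\end{equation}
Let $\yy$ solve $\dot\yy=\sL\yy+\delta\sL\,\bb$ with $\yy(0)=0$. For $t\le t_*$, variation of constants gives
\[
\yy(t)=\frac{\bb^+(t)}{\mathfrak w}\int_0^t\det(\bb^-,\delta\sL\,\bb)+\frac{\bb^-(t)}{\mathfrak w}\int_0^t\det(\delta\sL\,\bb,\bb^+).
\]
By Lemma~\ref{lem:airy}(a),(c), it follows that
\[
|\cA|\lessapprox\bar A,\qquad|\yy|\lessapprox\bar AE,\qquad|\yy-\cA\bb^+|\lessapprox\iota(t_*)\le2\e\bar A\qquad\text{on }[0,t_*].
\]
For the last bound, note that the first integral in $\yy-\cA\bb^+$ runs over $[t,t_*]$, where $E\ge E(t)$.

On $[0,t_*]$ we have $\tilde z=\e\bb f+O_\tau(\e^2)$ by \eqref{tuned} and \eqref{dz}. So, by \eqref{quasi} and \eqref{diff},
\[
(\pa_t-\cL)(\delta z-\e\yy f)=O_\tau\big(\e^2\iota+\e\|\delta z\|+\e^2|\yy|\big)=O_\tau(\e^2\bar AE).
\]
Lemma~\ref{lem:lin}(a) now gives $\|\delta z-\e\cA\bb^+f\|\lessapprox\e^2\bar A$ on $[0,t_*]$. On all of $[0,T]$, \eqref{quasi} and \eqref{Xi}--\eqref{dz} give
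\[
(\pa_t-\cL)(\delta z-\e\cA\bb^+f)=O_\tau(\e^2\bar A+\e\iota).
\]
The propagator is $O_\tau(1)$ after $t_*$. This proves \eqref{wave}, including the bound on the time derivative.

\smallskip\noindent\emph{Step 3: the output.}
By \eqref{v}, \eqref{tuned} and \eqref{wave}, we have in $C^1([0,t];L^2)$
\[
(\xi,\hat v)=\e(b,\dot b)f+O_\tau(\e^2),\qquad\delta(\xi,\hat v)=\e\cA\,(b^+,\dot b^+)f+O_\tau\big(\e^2\bar A+\e\iota(t)\big),
\]
and the same holds with $v$ in place of $\hat v$. We insert these expansions into $\Phi$ and $\Psi$. We use \eqref{n}, \eqref{hydro}, $\|f_1\|\lessapprox\e$, and the bound $|\bb^-||\bb^+|\lessapprox E(0)$. The result is, in $C^1([0,t])$,
\[
\delta\Phi=\e^2\cA\,\sigma N^2\dot h+O_\tau\big(\e^3\bar A+\iota(t)\big),\qquad
\delta\Psi=-2\e^2\cA\,\sigma^2(\dot b^+)^2+O_\tau\big(\e^3\bar A+\iota(t)\big).
\]
The differences of the negligible terms are also $O_\tau(\e^3\bar A+\iota(t))$ in $C^1([0,t])$. The two layers have the same moments at $t=0$, and $Y^\circ$ solves $\dot Y^\circ=\nu Y^\circ+\sigma N^2\dot h$ with $Y^\circ(0)\lessapprox E(0)$. We subtract the equations of Lemma~\ref{lem:mom} for the two layers and solve successively for $\delta Y$, $\delta Q$ and $\delta I$. This gives
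\[
\big|\delta(Y,\dot Y,Q,I)-\e^2\cA\,(Y^\circ,\dot Y^\circ,Q^\circ,I^\circ)\big|_t\lessapprox\e^3\bar A+\ell^{-2}\iota(t).
\]
The formulas for $\omega$ and $\Pi$ in Lemma~\ref{lem:mom} now yield \eqref{sharp}.
\end{proof}

\subsection{The gain}
Fix $\mu\in\sS$. In the rest of this section, $b_q^\pm$, $E_q$, $\mathfrak w_q$, $h_q$, $\mu_q^\circ$ and $\cA_q$ refer to the input $V^{(q)}[\mu]$. Define
\[
\mathcal I_q=\int_0^{t_*^q}\ddot h_{q+1}\,(b_q^-)^2\,dt,\qquad
\Gamma_q=\frac{N_q^2\,N_{q+1}^2\,\ell_{q+1}^4\,\e_{q+1}^2}{2\pi(\tau_q-\tau_{q+1})^2\,\mathfrak w_q}\;\mathcal I_q .
\]
We shall see that $\Gamma_q$ is the gain from level $q+1$ to level $q$. The next lemma rules out cancellation.

\begin{lem}\label{lem:gain}
We have $\mathcal I_q>0$ and $\mathcal I_q\sim\tau_q^{-1}$. Consequently $\Gamma_q\ge e^{c\la_q^3}$.
\end{lem}

\begin{proof}
The upper bound follows from \eqref{circ2}. Let $\phi=(b_q^-)^2$. On $[0,t_*^q]$ we have $\ddot b^-=-2\nu\dot b^-+\gamma^2b^-$, so
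\[
\ddot\phi=2(\dot b^-)^2-4\nu b^-\dot b^-+2\gamma^2\phi\ge2(\gamma^2-\nu^2)\phi .
\]
We integrate by parts twice. The boundary terms vanish at $t_*^q$, and they are $O_\tau(E_{q+1}(0))$ at $0$. Since $0\le h_{q+1}\lesssim1$, we obtain
\[
\mathcal I_q\ge2\int_0^{t_*^q}h_{q+1}\,\gamma^2\phi\,dt-O_\la(\tau_q).
\]
By Lemma~\ref{lem:airy}(b), both $h_{q+1}$ and $\phi$ are at least $\frac14$ on an interval of length $c\tau_{q+1}\la_{q+1}^{-3}$ ending at $t_*^{q+1}$. On this interval $\gamma\ge c\la_q^3/\tau_q$. With \eqref{par}, this proves the lower bound. The bound on $\Gamma_q$ follows from $\mathfrak w_q\lessapprox E_q(0)\le e^{-c\la_q^3}$ and \eqref{par}.
\end{proof}

For $q\ge0$ we define amplitudes, signal levels and barriers by
\[
A_0=\e_0^2,\qquad A_{q+1}=\frac{A_q}{\Gamma_q},\qquad s_{q+1}=A_{q+1}|\mu_{q+1}^\circ|_{2\tau_q},\qquad B_q(t)=s_{q+1}\Big(1+\e_q\frac{E_q(t)}{E_q(0)}\Big).
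\]
By \eqref{circ3} and Lemma~\ref{lem:gain},
\begin{equation}\label{As}
A_q\sim\frac{N_q^2\,s_{q+1}}{\tau_q\,\mathfrak w_q},\qquad\text{hence}\qquad s_{q+1}\lessapprox A_qE_q(0)\lessapprox s_{q+1}.
\end{equation}
Using \eqref{par} as well, we have
\begin{equation}\label{Asmall}
A_q\le\e_q^2,\qquad\qquad A_j\le s_{q+1}\quad\text{for }j\ge q+2 .
\end{equation}

\begin{defn}
For $\vt\in[0,1]$, let $\sS^\vt$ be the set of $\tilde\mu\in\sS$ for which there are numbers $\vt_j$, $j\ge1$, with $|\vt_j-\vt|\le\tau_j^{1/2}$, such that $\delta\mu=\tilde\mu-\mu$ satisfies
\begin{equation}\label{set}
\big|\delta\mu_j-\mathbf 1_{\{j=q+1\}}\vt_jA_j\mu_j^\circ\big|_t\le\e_j^{1/2}B_q(t)\qquad\text{for all }j,q\ge0\text{ and }t\le2\tau_q .
\end{equation}
\end{defn}

Letting $q\to\infty$ in \eqref{set}, we see that $|\delta\mu_j|_0=0$ for all $j$. So Lemma~\ref{lem:outer}(d) applies to every $\tilde\mu\in\sS^\vt$, and
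\begin{equation}\label{iota}
S(t)\le CB_q(t),\qquad\iota_j(t):=|\delta V^{(j)}|_t\le\tau_j^{-C}B_q(t)\qquad\text{for all }j,q\text{ and }t\le2\tau_q .
\end{equation}

\subsection{Transfer to the next layer}
\begin{lem}\label{lem:transfer}
If $\tilde\mu\in\sS^\vt$, then $\cA_q\big[V^{(q)}[\tilde\mu]\big]=A_q\big(\vt_{q+1}+O_\la(\tau_q)\big)$ for all $q\ge0$.
\end{lem}

\begin{proof}
Let $t\le2\tau_q$. Write $\tau=\tau_q$, $s=s_{q+1}$ and $k=A_{q+1}\ell_{q+1}^4\e_{q+1}^2$. Then $kN_{q+1}^2\sim s\tau^2$ by \eqref{circ3}. By \eqref{set} and Lemma~\ref{lem:outer}(c), the field $V^\sharp$ of Lemma~\ref{lem:outer}(d) satisfies
\[
|V^\sharp-\vt_{q+1}V^\circ|_t\le B_q(t),\qquad V^\circ:=A_{q+1}(\cK_{q+1}\mu_{q+1}^\circ)(\bc_q-\bc_{q+1}+\cdot).
\]
At this distance from the origin, $G_{q+1}=G$. Therefore
\[
V^\circ(t,x)=k\Big(-I_{q+1}^\circ\,\pa_1\na^\perp G+Q_{q+1}^\circ\,\pa_1\pa_2\na^\perp G\Big)(de_2+x)-k(2\pi)^{-2}\dot Y_{q+1}^\circ\,e_2 ,
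\]
where $d(t)=(\tau_q-\tau_{q+1})(1+O(\tau))$ and $|\dot d|\le Cd$. We have $\pa_1^2G(de_2)=(2\pi d^2)^{-1}+O(1)$. So \eqref{circ2} gives
\[
|V^\circ(t,0)|\lesssim\frac s\tau,\qquad|\na V^\circ(t,0)|\lesssim\frac s{\tau^2},\qquad\pa_tV_2^\circ(t,0)=g^\circ+O_\la\Big(\frac s\tau\Big),
\]
where
\[
g^\circ=-\frac{kN_{q+1}^2\,\ddot h_{q+1}}{2\pi(\tau_q-\tau_{q+1})^2},\qquad|g^\circ|\lesssim\frac s{\tau^2}.
\]
Lemma~\ref{lem:outer}(d) and \eqref{iota} now give $|\delta V^{(q)}-\vt_{q+1}V^\circ|_t\lesssim B_q(t)/\tau$. We integrate $\delta\nu$ in time, and use $\tilde\sigma=1+O(\tau)$, to obtain at level $q$
\[
|\delta\sigma|\lesssim B_q/\tau,\qquad\delta(g\sigma)=\vt_{q+1}\,g^\circ+O_\la(B_q/\tau).
\]
By Lemma~\ref{lem:airy}(b),(c), we have on $[0,t_*^q]$
\[
B_q\,(b^-+\tau|\dot b^-|)\lesssim s,\qquad|b|+\tau|\dot b|\lesssim1,\qquad b\,b^-=(b^-)^2+O_\tau(E_q(0)).
\]
We insert these estimates into \eqref{amp} and recall that $\tau^{-3}\le N_q^2$. This gives
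\[
\cA_q=-\vt_{q+1}\frac{N_q^2}{\mathfrak w_q}\int_0^{t_*^q}g^\circ(b^-)^2\,dt+O_\la\Big(\frac{N_q^2s}{\mathfrak w_q}\Big).
\]
The first term is $\vt_{q+1}\Gamma_qA_{q+1}=\vt_{q+1}A_q$. The second is $O_\la(\tau A_q)$ by \eqref{As}.
\end{proof}

\section{Proofs of the key propositions}\label{sec:key}

Both proofs use the Schauder--Tychonoff theorem: a continuous self-map of a non-empty compact convex subset of a Hausdorff locally convex space has a fixed point.

\subsection{Proof of Proposition \ref{prop:ref}}
Map $\mu\in\sS$ to the sequence of outputs of the tuned layers of the inputs $V^{(q)}[\mu]$. By \eqref{outest}, this map takes values in $\sS$. It is continuous by Lemma~\ref{lem:outer}(b), Lemma~\ref{lem:tuned} and \eqref{outest}. A fixed point, together with its tuned layers, is a configuration. \qed

\subsection{Proof of Proposition \ref{prop:bif}}
Let $(\mu,z)$ be the configuration just constructed, and define $\sS^\vt$ relative to $\mu$. This set is convex. It is closed in $\sS$, and hence compact, because the numbers $\vt_j$ range over compact intervals and the norms in \eqref{set} are lower semicontinuous. Below, $\lessapprox$ refers to level $j$.

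\smallskip\noindent\emph{The set $\sS^\vt$ is not empty.}
Let $\psi_j(t)=1-\chi(t/2\tau_{j+1})$, $\vt_j=\vt$ and $\delta\mu_j=\vt A_j\psi_j\mu_j^\circ$. Then $\mu+\delta\mu\in\sS$ by \eqref{outest} and \eqref{circ1}. We check \eqref{set} using \eqref{circ1}.
\begin{itemize}
\item For $j<q$, the left side vanishes.
\item For $j=q$, it is $\lessapprox\ell_j^4A_jE_j(t)\lessapprox\ell_j^4\e_j^{-1}B_q(t)$, by \eqref{As}.
\item For $j=q+1$, it is $\lessapprox\ell_j^4\e_j^2A_jE_j(0)\lessapprox E_j(0)B_q(t)$, by Lemma~\ref{lem:airy}(a) and \eqref{circ3}.
\item For $j\ge q+2$, it is $\lessapprox\ell_j^4A_j\le\ell_j^4B_q(t)$, by \eqref{Asmall}.
\end{itemize}

\smallskip\noindent\emph{A map on $\sS^\vt$.}
Let $\tilde\mu\in\sS^\vt$. By \eqref{iota} with $q=j$, together with \eqref{As} and \eqref{Asmall}, hypothesis \eqref{hyp} holds at each level $j$ with $\bar A_j=\tau_j^{-C}A_j\le\e_j$. Proposition~\ref{prop:resp} provides a layer $\tilde z_j$, driven by $V^{(j)}[\tilde\mu]$, with $\tilde z_j(0)=z_j(0)$. Let $\mu_j'$ be its output. By \eqref{outest}, $\mu'\in\sS$. The map $\tilde\mu\mapsto\mu'$ is continuous, by Lemma~\ref{lem:outer}(b) and continuous dependence for \eqref{ODE}.

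We claim that $\mu'\in\sS^\vt$, with the numbers $\vt_j'=\cA_j[V^{(j)}[\tilde\mu]]/A_j$. By Lemma~\ref{lem:transfer} and \eqref{par},
\[
|\vt_j'-\vt|\le\tau_{j+1}^{1/2}+\tfrac12\tau_j^{1/2}\le\tau_j^{1/2}.
\]
It remains to check \eqref{set} for $\mu'$. Since $\mu_j$ is the output of $z_j$, estimates \eqref{crude} and \eqref{sharp} apply to $\mu_j'-\mu_j$. Let $t\le2\tau_q$, and recall \eqref{iota}.
\begin{itemize}
\item For $j<q$ we have $E_j(t)\le2E_j(0)$, so $\Xi_j(t)\le2\iota_j(t)\lessapprox B_q(t)$.
\item For $j=q$ we have $\Xi_j(t)\lessapprox s_{q+1}E_q(t)/E_q(0)\le\e_j^{-1}B_q(t)$.
\item For $j\ge q+2$, \eqref{Xi} and \eqref{Asmall} give $\Xi_j(t)\le2\bar A_j+\iota_j(t)\lessapprox B_q(t)$.
\end{itemize}
In these three cases \eqref{crude} gives $|\mu_j'-\mu_j|_t\lessapprox\e_jB_q(t)$. For $j=q+1$, \eqref{sharp} and \eqref{circ3} give
\[
|\mu_j'-\mu_j-\vt_j'A_j\mu_j^\circ|_t\lessapprox\ell_j^4\e_j^3A_j+\ell_jB_q(t)\lessapprox\e_jB_q(t).
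\]
Since $\tau_j^{-C}\e_j\le\e_j^{1/2}$, the claim follows.

\smallskip\noindent\emph{Conclusion.}
Let $\mu^\vt\in\sS^\vt$ be a fixed point of this map, and let $z^\vt$ be the corresponding layers. Then $(\mu^\vt,z^\vt)$ is a configuration with $z_q^\vt(0)=z_q(0)$ and $|\mu_q^\vt-\mu_q|_0=0$.

Finally, let $\vt\neq\vt'$. We use \eqref{set} with $j=q+1$ and $t=2\tau_j$, so that $B_q(t)\le2s_j$. By \eqref{circ3},
\[
|\mu_j^\vt-\mu_j^{\vt'}|_{2\tau_j}\ge\Big(\la_j^{-C}\big(|\vt-\vt'|-2\tau_j^{1/2}\big)-4\e_j^{1/2}\Big)s_j>0
\]
for all large $j$. \qed

\appendix
\section{Some technical lemmas}\label{app:tech}

\begin{proof}[Proof of Lemma~\ref{lem:bg}]
Start from the steady cellular flow $u^{\rm c}=-\na^\perp(\sin x_1\cos x_2)$. On the axis $x_1=0$, its vertical velocity is $-\cos x_2$ and its vertical acceleration is $-\sin x_2\cos x_2$. At the origin, this acceleration, its $x_2$ derivative and its material derivative equal $0$, $-1$ and $1$.

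Let $\bar u$ be the mean-free solution with initial vorticity $(1-\chi(|x|/r))\curl u^{\rm c}$, where $r$ is small. Since $\curl u^{\rm c}$ vanishes at the origin, the removed vorticity is $O(r^{1/2})$ in $C^{1/2}$ and $O(r^{3/2})$ in $L^4$. Thus $\bar u(0)-u^{\rm c}$ is $O(r^{1/2})$ in $C^{1,1/2}$ and $O(r^{3/2})$ in $C^{1/2}$.

The acceleration of a homogeneous Euler flow $u$ is $\mathcal Q(u,u)$, where $\mathcal Q(u,v)=\na\Delta^{-1}\div(u\cdot\na v)$. On divergence-free fields, $\mathcal Q$ is symmetric and bounded from $C^{1,1/2}\times C^{1,1/2}$ to $C^{1,1/2}$, and from $C^{1/2}\times C^{1,1/2}$ to $C^{1/2}$. The material derivative of the acceleration is
\[
2\mathcal Q\big(\mathcal Q(u,u)-u\cdot\na u,\,u\big)+u\cdot\na\mathcal Q(u,u).
\]
So, at $t=0$, the acceleration changes by $O(r^{3/2})$, while its gradient and its material derivative change by $O(r^{1/2})$. Therefore $\bar g(0,\cdot)$ has a zero on the axis within $O(r^{3/2})$ of the origin, inside the irrotational disc of radius $r$. A vertical translation finishes the proof.
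\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:outer}]
We have $\|\cK_j\mu_j\|_{C^{1,1}([0,T];C^{30})}\le\tau_j^{-C}\e_j$, and the sum of these norms is at most $\e_0^{1/2}$. For fixed $|y|\le\tau_0$, system \eqref{outer} is thus the planar vorticity equation with an additional small, smooth, divergence-free drift, coupled to a Lipschitz differential equation for the bounded sequence $(\bc_q)$. The usual iteration is bounded for $\Omega$ in $H^{20}$, and it contracts in $\|\Omega\|_{L^2}+\sup_q|\bc_q|$. It gives a unique solution on an interval depending only on $\bar u$, which contains $[0,T]$. Uniqueness implies symmetry.

The $H^{19}$ energy estimate for $\Omega-\curl\bar u$, together with the equations for the time derivatives, gives
\begin{equation}\label{close}
\|\bV-\bar u\|_{C^{1,1}([0,T];C^{13})}\le C\e_0^{1/2}.
\end{equation}
The centres are trajectories of $\bV$, and $\supp\Omega$ moves with $\bV$. Since $T$ is small, (a) follows.

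Let $\mathbf g=(\pa_t+\bV\cdot\na)\bV_2$. At $t=0$ we have
\[
\pa_t\bV=-\na^\perp G*(\bV\cdot\na\bar\omega_0)+\sum_j\big(\cK_j\dot\mu_j-\bV(0,\bc_j)\cdot\na\cK_j\mu_j\big)(\cdot-\bc_j).
\]
So the value $\mathbf g(0,ye_2)$ is an explicit function of $y$, $\mu(0)$ and $\dot\mu(0)$. As a function of $y$, it differs from $\bar g(0,ye_2)$ by $O(\e_0^{1/2})$ in $C^1$. By Lemma~\ref{lem:bg}, it has a unique zero in $[-\tau_0,\tau_0]$, which depends continuously on $\mu$. This is our choice of $y$.

Since $\pa_tV_2^{(q)}(t,0)=\mathbf g(t,\bc_q)$, Lemma~\ref{lem:bg} and \eqref{close} give \eqref{g}. Each $\omega_j$ has mean zero, and $\Delta G_j=-(2\pi)^{-2}$ outside the annulus $\tau_j/10\le|x|\le\tau_j/5$. By (a), $V^{(q)}$ is therefore curl-free on $\mathbb B_q$. So it is an input.

For $j\le q$, part (c) follows from the bounds on $G_j$. For $j>q$, the kernel is evaluated only at distances at least $c\tau_q$ from the origin, where it equals $G$.

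In (d), the two solutions have the same $y$. Write
\[
\delta\bV=\sum_j(\cK_j\delta\mu_j)(\cdot-\bc_j)+\bV^\flat,\qquad\bV^\flat=\na^\perp G*\delta\Omega+\sum_j\big[(\cK_j\tilde\mu_j)(\cdot-\tilde\bc_j)-(\cK_j\tilde\mu_j)(\cdot-\bc_j)\big],
\]
and let $e=\|\delta\Omega\|_{L^2}+\sum_j\e_j^{1/2}|\delta\bc_j|$. The field $\bV^\flat$ is $O(e)$ in $L^2(\T^2)$, and also in $C^{12}$ on a fixed neighbourhood of the origin. The first sum in $\delta\bV$ is $O(S)$ on $\supp\Omega$. We have $(\pa_t+\tilde\bV\cdot\na)\delta\Omega=-\delta\bV\cdot\na\Omega$, and
\begin{equation}\label{dc}
|\delta\dot\bc_q|\le C|\delta\bc_q|+Ce+|V^\sharp(t,0)|,\qquad|V^\sharp|_t\le\tau_q^{-C}S(t).
\end{equation}
Hence $\dot e\le C(e+S)$, and so $e\le CS$. The same equations then give $\|\pa_t\delta\Omega\|_{H^{-1}}+\sum_j\e_j^{1/2}|\delta\dot\bc_j|\le CS$. Thus $\bV^\flat$ and $\pa_t\bV^\flat$ are $O(S)$ in $C^{12}$ near the origin. Finally,
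\[
\delta V^{(q)}-V^\sharp=\bV^\flat(\bc_q+\cdot)+\tilde\bV(\tilde\bc_q+\cdot)-\tilde\bV(\bc_q+\cdot),
\]
and (d) follows from (a) and \eqref{dc}.

The same computation applies to any $\mu,\tilde\mu\in\sS$, with $H^{-11}$ in place of $H^{-10}$ and with $|\delta y|$ added to $S$. This gives the continuity in (b).
\end{proof}

\section{Proof of Theorem \ref{thm:uniq}}

Let $(\vr,u)$ and $(\tilde\vr,\tilde u)$ be two solutions with the same data. Let $\mathsf a$ and $\tilde{\mathsf a}$ be the inverses of their flow maps, lifted to $\R^d$. Then $\vr=\vr_0\circ\mathsf a$ and $\tilde\vr=\vr_0\circ\tilde{\mathsf a}$, and
\begin{align*}
(\pa_t+\tilde u\cdot\na)\,\delta\mathsf a&=-\delta u\cdot\na\mathsf a,\\
\tilde\vr\,(\pa_t+\tilde u\cdot\na)\,\delta u+\na\delta p&=-\tilde\vr\,\delta u\cdot\na u-\delta\vr\,(\pa_tu+u\cdot\na u).
\end{align*}
Here constants may depend on the two solutions. Since $\vr_0\in\LL^2$, we have $|\delta\vr|\le C(R^2|\delta\mathsf a|+e^{-R})$ for every $R\ge1$. Hence
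\[
\mathcal E=R\,\|\delta\mathsf a\|_{L^2}+\|\tilde\vr^{1/2}\delta u\|_{L^2}\qquad\text{satisfies}\qquad\dot{\mathcal E}\le CR\,\mathcal E+Ce^{-R}.
\]
It follows that $\mathcal E(t)\le Ce^{(Ct-1)R}$. Letting $R\to\infty$, we find that the solutions agree for $t<1/C$. Finitely many repetitions cover $[0,T]$. \qed

\end{document}
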